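\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,textheight=9in,textwidth=7in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\tl}{\tilde}
\newcommand{\mc}{\mathcal}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Global regularity for rapidly rotating Boussinesq flow with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
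We study the three-dimensional rotating, stably-stratified Boussinesq equations with no-slip boundary conditions. The container is either invariant under translation in one direction or a solid of revolution which avoids its axis, and its smooth cross-section has any shape. For arbitrary $H^1$ initial data, with no symmetry and no smallness of the quasi-geostrophic part, we prove that the solution is globally smooth once the rotation is fast enough. When the rotation axis is transverse to the direction of symmetry, as in the infinite layer between rigid plates, the required rate is a fixed power of the size of the data. When it is parallel, we also show that the barotropic flow follows the two-dimensional Navier--Stokes equations. The results include the rotating Navier--Stokes equations as a special case. They rest on a dispersive estimate for the no-slip problem whose proof uses no boundary layer expansion and no information about the reflection of inertial waves.
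\end{abstract}

\section{Introduction}

\subsection{Background}
Let $\D$ be a container which rotates about a unit vector $e$, and let $e_g$ be the unit vector opposite to gravity. The velocity $u$ and temperature fluctuation $\theta$ of a stably-stratified fluid in $\D$ obey
\begin{equation}\label{e:B}
\begin{aligned}
\p_t u+u\cdot\nabla u+\Omega\, e\times u+\nabla p&=\Delta u+\Gamma\theta e_g,\qquad \dv u=0,\\
\p_t\theta+u\cdot\nabla\theta&=\kappa\Delta\theta-\Gamma\, u\cdot e_g,\\
u=0,\quad\theta&=0\qquad\text{on }\p\D .
\end{aligned}
\end{equation}
Here the viscosity has been scaled to one, $\kappa>0$ is the inverse Prandtl number, $\Omega$ measures the rotation rate, and $\Gamma\geq0$ is the buoyancy frequency. We write $v=(u,\theta)$. Taking $\Gamma=0$ gives the rotating Navier--Stokes equations for $u$.

The Coriolis force does no work, but it makes the three-dimensional part of the flow oscillate rapidly. A central result of the mathematical theory is that these oscillations prevent singularities in domains where the fluid meets no rigid wall. Laboratory and geophysical flows do meet walls, and walls control much of their behavior \cite{Gre}. In this work we ask whether rapid rotation still prevents singularities when the fluid sticks to the boundary.

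\subsection{Overview of mathematical literature}
Babin, Mahalov and Nicolaenko proved global regularity for large data and large $\Omega$ in periodic boxes, first by analyzing resonant wave interactions for rotating flow and then with stratification \cite{BMN1,BMN2}; see \cite{CS} for recent work on near resonances. In $\R^3$ the waves disperse, and Strichartz estimates give the analogous result \cite{CDGG}, with explicit thresholds \cite{IT} and with stratification \cite{Cha,IMT}. Gallay and Roussier-Michon \cite{GRM} treated a vertically periodic layer; see also \cite{OT}.

Goh and Wayne \cite{GW} extended \cite{GRM} to the Boussinesq equations in a layer with periodic or stress-free conditions. Their global existence theorem holds for fixed $\Gamma$ and large $\Omega$, provided that the quasi-geostrophic part of the data is small. They ask what can be said for arbitrary data and for realistic boundary conditions. Their question is our starting point.

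With no-slip walls the literature has concentrated on Ekman layers, usually in a scaling where the viscosity vanishes with the Rossby number. Convergence of weak solutions is known between flat plates \cite{GM,Mas,CDGG} and in cylinders \cite{BDG}, and oscillating layers are stable under suitable hypotheses \cite{MR1}. To our knowledge, global regularity for arbitrary data at fixed viscosity has not been proved in the presence of a no-slip wall, even between two flat plates.

\subsection{The role of walls}
The regularity results above use the fact that the Coriolis operator commutes with derivatives, so that Sobolev estimates are uniform in $\Omega$. Walls destroy this property in two ways. First, they create boundary layers. We will see in Corollary \ref{c:spin} that the $H^1$ norm of the solution can be unbounded as $\Omega\to\infty$. Second, a sloping wall changes the wavelength of the inertial waves which it reflects. Repeated reflections can focus smooth data onto a \emph{wave attractor} \cite{Maas,CSR,DWZ}. Rotation may therefore carry energy to small scales by itself, and for a general cross-section the spectrum of the wave operator is not known.

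\subsection{Our results}
Let $\Sigma\subset\R^2$ be a connected open set which lies in a strip. We assume that $\Sigma$ is uniformly smooth: the signed distance $d$ to $\p\Sigma$, positive in $\Sigma$, has bounded derivatives of all orders on $\{|d|<d_0\}$ for some $d_0>0$. We use coordinates $(x,y)\in\Sigma\times Y$ and consider three kinds of container.
\begin{description}
\item[Channels.] $\D=\Sigma\times Y$ with $Y=\R$ or $Y=\R/L\Z$. The vector $e$ is not parallel to the $y$-axis, and $e_g$ is arbitrary.
\item[Annuli.] $\D=\{(r\cos y,r\sin y,z):x=(r,z)\in\Sigma\}$ with $Y=\R/2\pi\Z$. The set $\overline\Sigma$ is compact in $\{r>0\}$, and $e=e_g$ points along the $z$-axis.
\item[Tanks.] $\D=\Sigma\times Y$ with $Y=\R/L\Z$, and $e=e_g$ points along the $y$-axis.
\end{description}
Channels include the layer $\R^2\times(0,1)$ with any rotation axis, layers over ridges, and ducts of any smooth shape. For a tank, the solutions with $u\cdot e$ and $\theta$ odd in $y$, and the other components even, describe a vertical cylinder with a no-slip side wall and the stress-free lids of \cite{GW}.

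Let $V$ be the $H^1$ closure of the smooth, compactly supported, divergence-free fields in $\D$, and fix $\sigma=10^{-5}$.

\paragraph{Global existence in channels and annuli}
\begin{Theorem}\label{t:1}
Let $\D$ be a channel or an annulus. There is a constant $C=C(\D,e,\kappa)$ with the following property. If $v_0\in V\times H^1_0(\D)$, $\Gamma\geq0$, and
\[
|\Omega|\geq C\big(1+(1+\Gamma)\|v_0\|_{H^1}\big)^{1/\sigma},
\]
then \eqref{e:B} has a unique global strong solution with $v(0)=v_0$. It is smooth on $\overline\D\times(0,\infty)$, decays exponentially in $H^1$, and satisfies
\[
\|u\|_{L^4(\R_+;L^4_xL^\infty_y)}\leq C|\Omega|^{-\sigma}(1+\Gamma)\|v_0\|_{H^1}.
\]
\end{Theorem}

\paragraph{Global existence and barotropic dynamics in tanks}
In a tank the $y$-independent flows do not feel the rotation. We write $u=\bar u+\tl u$, where the barotropic part $\bar u$ is the average in $y$, and we let $\bar u_h$ be its component in the plane of $\Sigma$.

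\begin{Theorem}\label{t:2}
Let $\D$ be a tank. There is a constant $C=C(\D,\kappa)$ such that, if $v_0\in V\times H^1_0(\D)$, $\Gamma\geq0$, and
\[
|\Omega|\geq C\big(1+(1+\Gamma)\|v_0\|_{H^1}\big)^{1/\sigma}\exp\big(C\|v_0\|_{L^2}^4\big),
\]
then \eqref{e:B} has a unique global strong solution with $v(0)=v_0$. It is smooth on $\overline\D\times(0,\infty)$ and decays exponentially in $H^1$. Moreover, let $u^{2D}$ solve the two-dimensional Navier--Stokes equations in $\Sigma$ with no-slip conditions and initial value $\bar u_h(0)$, and set $\epsilon=|\Omega|^{-\sigma}(1+\Gamma)\|v_0\|_{H^1}\exp(C\|v_0\|^4_{L^2})$. Then
\[
\|\tl u\|_{L^4(\R_+;L^4_xL^\infty_y)}\leq C\epsilon,\qquad \sup_{t\geq0}\|\bar u_h(t)-u^{2D}(t)\|_{L^2}\leq C\epsilon^2 .
\]
\end{Theorem}

\begin{Remark}
Only the container is symmetric: the data are fully three-dimensional. We have not tried to optimize $\sigma$. Our proof does not cover containers without symmetry, solids of revolution which meet the axis (such as a ball or a spherical shell), cross-sections with corners, or the regime $\Gamma\sim\Omega$.
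\end{Remark}

The proof has three steps. Derivatives in $y$ commute with the linear equation, and with some regularity in $y$ the nonlinearity behaves as it does in two dimensions. It is thus enough to show that the linear solution is small in $L^4_{t,x}$. Next, because of the no-slip condition, the velocity can be extended by zero across the wall. At scales larger than the Ekman thickness $|\Omega|^{-1/2}$, this extension nearly solves the \emph{free} inertial wave equation, and so it disperses. Finally, tangential derivatives grow at most to size $|\Omega|^{1/3}$, however the waves are focused. Structures as thin as the Ekman layer are therefore long and flat, and are small in $L^4$ for that reason. The last two steps overlap because $1/3<1/2$.

Several ingredients have precedents. Navier--Stokes estimates with regularity in one direction appear in \cite{Ift,CDGG}. The idea that a fast skew operator with no eigenfunction in the energy space forces rapid decay is due to Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ}. Our cut-off at the wall recalls that of Kato \cite{Kato}, the summation of dispersive estimates over short time intervals follows \cite{BC,BGT}, and tangential derivative estimates are a standard tool for boundary layers \cite{MR2}.

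\paragraph{Outline of rest of work}
Section \ref{s:pre} sets up the anisotropic norms. Section \ref{s:disp} proves the dispersive estimate for the no-slip problem. Section \ref{s:glob} proves Theorems \ref{t:1} and \ref{t:2}. Two estimates on $\R^2\times Y$ are left to Appendix \ref{a:lin}.

\section{Preliminaries}\label{s:pre}
We write $\|\cdot\|$ for the spatial $L^2$ norm. Constants, including those implied by $\lesssim$, depend only on $\D$, $e$ and $\kappa$. Reversing $e$, and in a tank also $y$, if necessary, we take $\Omega>0$. We assume throughout that $\Omega$ exceeds a large constant.

\subsection{Strong solutions}
Let $H$ be the $L^2$ closure of $V$ and let $\PP$ be the orthogonal projection onto $H$. Let $A$ be the Stokes operator, and set $\mc Cu=\PP(e\times u)$, which is skew-adjoint on $H$ with norm at most one. We write $S(t)=\re^{-t(A+\Omega\mc C)}$. Poincar\'e's inequality holds on $H^1_0(\D)$ because $\Sigma$ lies in a strip.

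We use two standard facts about uniformly smooth domains \cite{Hey,Sohr}. First, if $u\in V$ solves $-\Delta u+\nabla p=f$, then
\begin{equation}\label{e:stokes}
\|u\|_{H^{j+2}}\lesssim\|f\|_{H^j}+\|u\|_{H^1}\qquad\text{for each }j\geq0 .
\end{equation}
In particular $D(A)=V\cap H^2$. Second, for $v_0\in V\times H^1_0$ there is a unique maximal strong solution $v\in C([0,T_*);H^1)\cap L^2_{\rm loc}([0,T_*);H^2)$ of \eqref{e:B}. It is smooth for $t>0$, and $T_*<\infty$ only if its $H^1$ norm is unbounded.

The Coriolis and buoyancy terms cancel in the energy identity, so that
\begin{equation}\label{e:en}
\|v(t)\|\leq\re^{-ct}\|v_0\|,\qquad\int_0^{T_*}\|\nabla v\|^2dt\lesssim\|v_0\|^2 .
\end{equation}

\subsection{Anisotropic norms and the barotropic part}
In an annulus we express vectors and tensors in the cylindrical frame. Every field is then a function on $\Sigma\times Y$, and the volume element is comparable to $dx\,dy$. In all three geometries the shifts in $y$ form a unitary group which commutes with $\nabla$, $\dv$, $\PP$, $A$ and $\mc C$. The same is true of $\Lambda=(1-\p_y^2)^{3/8}$, which satisfies
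\begin{equation}\label{e:Lam}
\|\Lambda f\|\lesssim\|f\|^{1/4}\|f\|_{H^1}^{3/4}.
\end{equation}
In a tank, $Qf=\bar f$ denotes the average in $y$. In a channel or an annulus we set $Q=0$. In all cases $\tl f=(1-Q)f$.

Let $X=L^4(\Sigma;H^{3/4}(Y))$. The space $H^{3/4}(Y)$ is an algebra and embeds in $L^\infty(Y)$. Using this and the two-dimensional Ladyzhenskaya inequality for the function $x\mapsto\|f(x,\cdot)\|_{H^{3/4}}$, we find
\begin{equation}\label{e:alg}
\|\Lambda(f\otimes g)\|\lesssim\|f\|_X\|g\|_X,\qquad \|f\|_X^2\lesssim\|\Lambda f\|\,\|\nabla\Lambda f\|\quad\text{if }\Lambda f\in H^1_0 .
\end{equation}

\begin{Lemma}\label{l:unif}
If $\p_tw+Aw+\Omega\mc Cw=\PP f+\PP\dv F$ on $(0,T)$, then, uniformly in $\Omega$ and $T$,
\[
\|w\|_{L^4_tX}\lesssim\|\Lambda w(0)\|+\|A^{-1/2}\Lambda\PP f\|_{L^2_tL^2}+\|\Lambda F\|_{L^2_tL^2}.
\]
\end{Lemma}
\begin{proof}
The energy estimate for $\Lambda w$ bounds $\|\Lambda w\|_{L^\infty_tL^2}+\|\nabla\Lambda w\|_{L^2_tL^2}$ by the right-hand side. Now apply \eqref{e:alg}.
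\end{proof}

\begin{Lemma}\label{l:cont}
If a maximal strong solution has $u\in L^4(0,T_*;X)$, then $T_*=\infty$ and $v$ decays exponentially in $H^1$.
\end{Lemma}
\begin{proof}
We have
\[
\|u\cdot\nabla v\|\lesssim\|u\|_{L^4_xL^\infty_y}\|\nabla v\|_{L^4_xL^2_y}\lesssim\|u\|_X\|\nabla v\|^{1/2}\|v\|_{H^2}^{1/2}.
\]
Testing \eqref{e:B} with $(Au,-\Delta\theta)$ and using \eqref{e:stokes} therefore gives
\[
\frac{d}{dt}\|\nabla v\|^2\lesssim\|u\|_X^4\|\nabla v\|^2+(\Omega^2+\Gamma^2)\|v\|^2 .
\]
By Gronwall's inequality and \eqref{e:en}, the $H^1$ norm is bounded, and so $T_*=\infty$. The same inequality bounds $\|\nabla v(t+1)\|^2$ by a multiple, independent of $t$, of $\int_t^{t+1}\|v\|^2_{H^1}$. This integral decays exponentially by \eqref{e:en} applied from time $t$.
\end{proof}

\section{Dispersive estimates}\label{s:disp}
Set $m=\Omega^{4\sigma}$, and let $\Pi$ be the spectral projection of $A$ onto $[0,m^2]$. The goal of this section is the following estimate.

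\begin{Proposition}\label{p:main}
If $u_0=\Pi u_0$ and $Qu_0=0$, then $\|S(t)u_0\|_{L^4(\R_+;X)}\lesssim\Omega^{-\sigma}\|u_0\|$.
\end{Proposition}

We normalize $\|u_0\|=1$ and write $u=S(t)u_0$. By \eqref{e:stokes}, $\|u_0\|_{H^j}\lesssim m^j$ for $j\leq4$. The shifts in $y$ preserve the range of $\Pi$, and their generator has norm $O(m)$ there. Hence $u_0$ contains only $y$-frequencies of size $O(m)$, and the same is true of $u(t)$.

The function $\p_tu$ solves the same equation as $u$, with initial value of norm at most $2\Omega$. The energy identity, applied to both, gives
\begin{equation}\label{e:basic}
\|u\|\leq1,\qquad\|\p_tu\|\leq2\Omega,\qquad\|\nabla u\|^2=-\la\p_tu,u\ra\leq2\Omega,\qquad\|g\|_{L^2(\R_+)}\lesssim1,
\end{equation}
where $g(t)=\|\nabla u\|+\Omega^{-1}\|\nabla\p_tu\|$. Since $S(t)$ is an analytic semigroup, \eqref{e:stokes} shows that $u$ and its time derivatives lie in every $H^j$ for $t>0$.

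We separate large and small scales at a frequency $K$ between $\Omega^{1/3}$ and $\Omega^{1/2}$. Set
\[
\delta=\Omega^{-1/2},\qquad K=\Omega^{5/12},\qquad\mu=(\delta K)^{1/2}=\Omega^{-1/24}.
\]
We extend $u$ by zero to $\R^2\times Y$. Let $P_k$ and $P_{\leq k}$ be smooth Littlewood--Paley projections in all three variables of $\R^2\times Y$, with frequency thresholds rounded to powers of two. For $\mc X=L^2(\R_+;L^\infty_xL^2_y)$, Bernstein's inequality in $x$ reads
\begin{equation}\label{e:bern}
\|P_{\leq k}U\|_{\mc X}\lesssim k\|U\|_{L^2_tL^2},\qquad\|P_kU\|_{\mc X}\lesssim k\|P_kU\|_{L^2_tL^2}.
\end{equation}

\subsection{Extension across the wall}
The inviscid linear vorticity equation is $G=0$, where
\[
G=\p_t\curl u-\Omega\,(e\cdot\nabla)u .
\]
This expression is of first order in space, and $u,\p_tu\in H^1_0$. Hence extension by zero adds no boundary term to $G$. We also fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$, and put $\chi_\rho=\chi(d/\rho)$.

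\begin{Lemma}\label{l:wall}
Let $u=S(t)u_0$ with $\|u_0\|\leq1$ and $\|Au_0\|\leq\Omega$. Then \eqref{e:basic} holds, and for $t>0$ and $\phi\in H^2(\D)$,
\[
|\la G,\phi\ra|\lesssim\Omega\mu\,g(t)\,[\phi],\qquad[\phi]:=\|\phi\|+K^{-1}\|\nabla\phi\|+K^{-2}\|\nabla^2\phi\| .
\]
\end{Lemma}
\begin{proof}
The derivation of \eqref{e:basic} used only these two hypotheses. In $\D$ we have $G=\Delta\curl u$, and so
\[
\la G,\phi\ra=\la G,(1-\chi_\delta)\phi\ra+\la\curl u,\Delta(\chi_\delta\phi)\ra .
\]
Integration along normals to the wall gives $\|f\|^2_{L^2(0<d<\delta)}\lesssim\delta\|f\|\,\|f\|_{H^1}$. Thus the norms of $\phi$ and $K^{-1}\nabla\phi$ in this layer are $O(\mu[\phi])$. Since $\|G\|\lesssim\Omega g$, the first term has the required bound. For the second term,
\[
\|\Delta(\chi_\delta\phi)\|\lesssim\big(K^2+\delta^{-1}K\mu+\delta^{-2}\mu\big)[\phi]\lesssim\Omega\mu[\phi].\qedhere
\]
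\end{proof}

By duality, it follows that
\begin{equation}\label{e:PG}
\|P_kG\|_{L^2_tL^2}\lesssim\Omega\mu\qquad\text{for }k\leq K .
\end{equation}
In an annulus, one tests with $r^{-1}P_k\phi$ to account for the volume element. We combine \eqref{e:PG} with the following estimate for the free equation, proved in Appendix \ref{a:free}.

\begin{Lemma}\label{l:free}
Let $U$ be a vector field on flat $\R^2\times Y$ with $U,\p_tU\in L^2_tL^2$, and let $G_U=\p_t\curl U-\Omega(e\cdot\nabla)U$. If $e$ is not parallel to the $y$-axis, then for all $k>0$ and $s\geq1$,
\[
\|P_kU\|_{\mc X}\lesssim s^{-1/6}\Big(k\|P_kU\|_{L^2_tL^2}+\frac s\Omega\|P_kG_U\|_{L^2_tL^2}\Big)+\|P_k\dv U\|_{L^2_tL^2}.
\]
If $e$ is parallel to the $y$-axis, $Y=\R/L\Z$, and $U$ has zero mean in $y$, the same holds with $s^{-1/6}$ replaced by $(k/s)^{1/6}$.
\end{Lemma}

\subsection{Large scales}
\begin{Lemma}\label{l:low}
In all three geometries, $\|P_{\leq K}u\|_{\mc X}\lesssim\Omega^{-1/4000}$.
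\end{Lemma}
\begin{proof}
By \eqref{e:basic}, $k\|P_ku\|_{L^2_tL^2}\lesssim1$ for every $k$. We will also use that $m\leq\Omega^{1/600}$.

\emph{Channels.} Apply Lemma \ref{l:free} to $U=u$ with $s=1/\mu$. By \eqref{e:PG}, $\|P_ku\|_{\mc X}\lesssim\mu^{1/6}$ for $k\leq K$. By \eqref{e:bern} and Poincar\'e's inequality, $\|P_{\leq\mu}u\|_{\mc X}\lesssim\mu$. There are $O(\log\Omega)$ dyadic scales between $\mu$ and $K$, and hence
\begin{equation}\label{e:chan}
\|P_{\leq K}u\|_{\mc X}\lesssim\mu^{1/6}\log\Omega\lesssim\Omega^{-1/150}.
\end{equation}

\emph{Annuli.} The proof of \eqref{e:chan} did not use the symmetry of $\D$. We first apply it in Cartesian coordinates on $\R^3=\R^2\times\R$, with the last axis orthogonal to $e$. The domain $\D$ is bounded, and the frequencies above $K$ contribute $O(K^{-1})$ in $L^2_tL^2$. We conclude that
\[
\|u\|_{L^2_tL^2}\lesssim\Omega^{-1/150}.
\]

Now let $U$ be the triple of cylindrical components of $u$, and treat $(r,y,z)$ as Cartesian coordinates. With $k_0=\Omega^{1/300}$, \eqref{e:bern} gives $\|P_{\leq k_0}U\|_{\mc X}\lesssim\Omega^{-1/300}$. The flat curl and divergence of $U$ differ from the true curl and divergence of $u$ by expressions $a(r)\p_yU+b(r)U$, with $a$ and $b$ smooth near $\overline\Sigma$. Since the $y$-frequencies are $O(m)$,
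\[
\|P_k(a\p_yU+bU)\|\lesssim k^{-1}m\|U\|_{H^1},
\]
and likewise for $\p_tU$. For $k_0\leq k\leq K$ we therefore have
\[
\Omega^{-1}\|P_kG_U\|_{L^2_tL^2}+\|P_k\dv U\|_{L^2_tL^2}\lesssim\mu+m/k_0\lesssim\Omega^{-1/600}.
\]
Lemma \ref{l:free} with $s=\Omega^{1/600}$ gives $\|P_kU\|_{\mc X}\lesssim\Omega^{-1/3600}$. Summing over $k$ proves the claim.

\emph{Tanks.} Here $u$ has zero mean in $y$, so $P_ku=0$ for $k$ below a fixed constant. Set $k_0=\Omega^{1/48}$. For $k\leq k_0$, Lemma \ref{l:free} with $s=1/\mu$ gives $\|P_ku\|_{\mc X}\lesssim(k_0\mu)^{1/6}=\Omega^{-1/288}$.

At larger $k$ the waves are slow and disperse poorly. Instead, we show that they are hardly excited. Let $\rho=\Omega^{-1/4}$ and
\[
f=\p_y^{-1}\curl(\chi_\rho u_0)\in D(A).
\]
Since $u_0$ vanishes on the wall, $\|u_0\|_{L^2(0<d<\rho)}\lesssim\rho m$. Thus $\|f\|\lesssim m$, while $\|Af\|\lesssim\|\chi_\rho u_0\|_{H^3}\lesssim\rho^{-3}$. The identity $e\times\curl w=\nabla(e\cdot w)-\p_yw$ shows that $\mc Cf=-\PP(\chi_\rho u_0)$. Setting $u'=S(t)f$, we obtain
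\[
u=\Omega^{-1}\p_tu'+S(t)r_0,\qquad r_0=\PP\big((1-\chi_\rho)u_0\big)+\Omega^{-1}Af,\qquad\|r_0\|\lesssim m\Omega^{-1/4}.
\]
By \eqref{e:bern} and the energy identity, $\|P_kS(t)r_0\|_{\mc X}\lesssim\|r_0\|$.

Lemma \ref{l:wall} applies to $u'/(Cm)$. Hence
\[
\Omega^{-1}\p_t\curl u'=\p_yu'+\Omega^{-1}G',\qquad\|P_kG'\|_{L^2_tL^2}\lesssim m\Omega\mu\quad\text{for }k\leq K .
\]
The field $u'$ is divergence free, its $y$-frequencies are $O(m)$, and $\|\nabla u'\|_{L^2_tL^2}\lesssim m$. For $k_0\leq k\leq K$ it follows that
\[
\|P_k\Omega^{-1}\p_tu'\|_{\mc X}\lesssim\|P_k\Omega^{-1}\p_t\curl u'\|_{L^2_tL^2}\lesssim m^2/k_0+m\mu\lesssim\Omega^{-1/60}.
\]
Summing over $k$ completes the proof.
\end{proof}

\subsection{Small scales}
We first bound the derivatives of $u$ along the wall.

\begin{Lemma}\label{l:tan}
Let $Z$ be a smooth divergence-free field on $\overline\D$ which is tangent to $\p\D$ and bounded with all its derivatives. Then $\sup_{t\geq0}\|Z\cdot\nabla u(t)\|\leq C_Z\,\Omega^{1/3}$.
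\end{Lemma}
\begin{proof}
Let $\mc Lw=Z\cdot\nabla w-w\cdot\nabla Z$. The flow of $Z$ consists of volume-preserving diffeomorphisms of $\D$, and pull-back by them preserves $V$. Taking difference quotients shows that $\mc L$ maps $V\cap H^2$ into $V$. The adjoint of $\mc L$ is $-\mc L-M$, where $M=\nabla Z+\nabla Z^T$ is a bounded matrix.

Put $W=\mc Lu$ and $E=\|W\|^2$. We test the equation for $u$ with $-\mc LW\in V$. Since $Z$ is tangent to the wall, integration by parts along $Z$ produces no boundary terms, and
\begin{align*}
-\la\p_tu,\mc LW\ra&=\tfrac12E'+O(\|\p_tu\|\,\|W\|),\\
-\Omega\la e\times u,\mc LW\ra&=\Omega\la e\times W,W\ra+O(\Omega\|u\|\,\|W\|),\\
-\la\nabla u,\nabla\mc LW\ra&=\|\nabla W\|^2+O(\|\nabla u\|\,\|\nabla W\|).
\end{align*}
The term $\la e\times W,W\ra$ vanishes. Adding these identities and using \eqref{e:basic}, we find
\[
E'+\|\nabla W\|^2\lesssim\Omega(1+E^{1/2}).
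\]
On the other hand, $E=-\la u,(\mc L+M)W\ra\lesssim\|\nabla W\|$. Therefore
\[
E'\leq-cE^2+C\Omega(1+E^{1/2}).
\]
The right side is negative when $E$ exceeds a constant multiple of $\Omega^{2/3}$. Since $E$ is continuous at $t=0$ and $E(0)\lesssim m^2\leq\Omega^{2/3}$, the lemma follows.
\end{proof}

We apply the lemma to three fields. Let $\psi_0$ equal $d$ for $|d|\leq d_0/2$, smoothly cut off to zero before $|d|=d_0$. Let
\[
\psi_1=\chi(4|d|/d_0)\sin x_1,\qquad\psi_2=\chi(4|d|/d_0)\cos x_1 .
\]
The planar fields $Z_j=\nabla^\perp\psi_j$ are tangent to $\p\Sigma$ and have bounded derivatives. Moreover $\max_j|Z_j|\geq1/2$ at every point of $\R^2$. In a channel or tank they are divergence free, and in an annulus the fields $Z_j/r$ are. Hence
\begin{equation}\label{e:co}
\sup_{t\geq0}\|u(t)\|_{\rm tan}\lesssim\Omega^{1/3},\qquad\|f\|_{\rm tan}:=\|f\|+\sum_{j=0}^2\|Z_j\cdot\nabla_xf\| .
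\end{equation}
In Appendix \ref{a:lady} we prove the anisotropic Ladyzhenskaya inequality
\begin{equation}\label{e:lady}
\|f\|^4_{L^4_xL^2_y}\lesssim\|f\|^2\,\|f\|_{\rm tan}\,\|f\|_{H^1},\qquad f\in H^1(\R^2\times Y).
\end{equation}

\begin{Lemma}\label{l:high}
The field $w=(1-P_{\leq K})u$ satisfies $\|w\|_{L^4_tL^4_xL^2_y}\lesssim\Omega^{-1/48}$.
\end{Lemma}
\begin{proof}
By Friedrichs' lemma, the commutators $[Z_j\cdot\nabla_x,P_{\leq K}]$ are bounded on $L^2$ uniformly in $K$. Thus $\|w\|_{\rm tan}\lesssim\Omega^{1/3}$ by \eqref{e:co}. Also $\|w\|\lesssim\min(1,K^{-1}\|\nabla u\|)$ and $\|w\|_{H^1}\lesssim\|\nabla u\|$. Then \eqref{e:lady} gives
\[
\int_0^\infty\|w\|^4_{L^4_xL^2_y}dt\lesssim\frac{\Omega^{1/3}}K\int_0^\infty\|\nabla u\|^2dt\lesssim\Omega^{-1/12}.\qedhere
\]
\end{proof}

\subsection{Completion of the linear estimate}
\begin{proof}[Proof of Proposition \ref{p:main}]
By H\"older's inequality and Lemma \ref{l:low},
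\[
\|P_{\leq K}u\|^2_{L^4_tL^4_xL^2_y}\leq\|P_{\leq K}u\|_{\mc X}\|P_{\leq K}u\|_{L^\infty_tL^2}\lesssim\Omega^{-1/4000}.
\]
With Lemma \ref{l:high}, this gives $\|u\|_{L^4_tL^4_xL^2_y}\lesssim\Omega^{-1/8000}$. Since the $y$-frequencies are $O(m)$, we conclude that $\|u\|_{L^4_tX}\lesssim m^{3/4}\Omega^{-1/8000}\leq\Omega^{-\sigma}$.
\end{proof}

\begin{Corollary}\label{c:lin}
Let $\p_tw+Aw+\Omega\mc Cw=\PP f$ with $w(0)=w_0\in V$, $Qw_0=0$ and $Qf=0$. Then
\[
\|w\|_{L^4_tX}\lesssim\Omega^{-\sigma}\big(\|\nabla w_0\|+\|f\|_{L^1_tL^2}+\|\Lambda f\|_{L^2_tL^2}\big).
\]
\end{Corollary}
\begin{proof}
The contribution of $\Pi w_0$ and $\Pi\PP f$ is bounded by Proposition \ref{p:main}, Duhamel's formula, and Minkowski's inequality. For the remainder we use Lemma \ref{l:unif}. Indeed, by \eqref{e:Lam},
\[
\|\Lambda(1-\Pi)w_0\|\lesssim m^{-1/4}\|\nabla w_0\|,\qquad\|A^{-1/2}\Lambda(1-\Pi)\PP f\|\leq m^{-1}\|\Lambda f\|,
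\]
and $m^{-1/4}=\Omega^{-\sigma}$.
\end{proof}

\section{Global existence and asymptotics}\label{s:glob}

\subsection{Global existence}
Let $v$ be the maximal strong solution of \eqref{e:B}. Since $(1-Q)(\bar u\otimes\bar u)=0$,
\[
\p_t\tl u+A\tl u+\Omega\mc C\tl u=\Gamma\,\PP(\tl\theta e_g)-\PP\dv(1-Q)\big(\tl u\otimes\tl u+\bar u\otimes\tl u+\tl u\otimes\bar u\big).
\]
Recall that $\bar u=0$ and $\tl u=u$ in a channel or an annulus. Put $a(t)=\|\tl u(t)\|_X$ and $b(t)=\|\bar u(t)\|_X$. By \eqref{e:alg}, $a\in L^4(0,t)$ for every $t<T_*$. By \eqref{e:en}, \eqref{e:Lam} and \eqref{e:alg}, together with $\Lambda\bar u=\bar u$,
\[
\int_0^{T_*}b^4\,dt\lesssim\|v_0\|^4,\qquad\|\tl\theta\|_{L^1_tL^2}+\|\Lambda\tl\theta\|_{L^2_tL^2}\lesssim\|v_0\| .
\]
We apply Corollary \ref{c:lin} to the initial value and the buoyancy, and Lemma \ref{l:unif} to the quadratic terms. For $t<T_*$ this gives
\begin{equation}\label{e:boot}
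\|a\|_{L^4(0,t)}\leq\epsilon_0+C_0\|a\|^2_{L^4(0,t)}+C_0\|ab\|_{L^2(0,t)},\qquad\epsilon_0=C_0\Omega^{-\sigma}(1+\Gamma)\|v_0\|_{H^1}.
\end{equation}
As long as $\|a\|_{L^4(0,t)}\leq1/(2C_0)$, we deduce that
\begin{equation}\label{e:boot2}
\|a\|_{L^4(0,t)}\leq\beta(t):=2\epsilon_0+2C_0\|ab\|_{L^2(0,t)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:1}]
Here $b=0$, and the hypothesis on $\Omega$ ensures that $2\epsilon_0<1/(2C_0)$. By \eqref{e:boot2} and continuity, $\|u\|_{L^4(0,T_*;X)}\leq2\epsilon_0$. Lemma \ref{l:cont} and the embedding $X\subset L^4_xL^\infty_y$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Divide $[0,T_*)$ into $N\lesssim1+\|v_0\|^4$ intervals $[t_{j-1},t_j)$, on each of which $2C_0\|b\|_{L^4}\leq1/2$. While \eqref{e:boot2} holds, H\"older's inequality gives
\[
\beta(t)\leq\beta(t_{j-1})+\tfrac12\beta(t)\qquad\text{for }t\in[t_{j-1},t_j).
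\]
Hence $\beta\leq2^{N+1}\epsilon_0$, and the hypothesis on $\Omega$ makes this less than $1/(2C_0)$. By continuity,
\begin{equation}\label{e:a}
\|a\|_{L^4(0,T_*)}\leq2^{N+1}\epsilon_0 .
\end{equation}
Since $b\in L^4(0,T_*)$ as well, Lemma \ref{l:cont} gives global existence and decay.

It remains to study $\bar u_h$. The buoyancy force has no horizontal component. The zero extension of $\bar u_h$ is divergence free in $\R^2$, so $e\times\bar u_h$ is a gradient. Thus $\bar u_h$ solves the two-dimensional Navier--Stokes equations with the force $-\dv_xQ(\tl u_h\otimes\tl u_h)$. By Ladyzhenskaya's inequality, the difference $w=\bar u_h-u^{2D}$ satisfies
\[
\frac d{dt}\|w\|^2\lesssim\|\nabla u^{2D}\|^2\|w\|^2+a^4,\qquad w(0)=0 .
\]
We have $\int_0^\infty\|\nabla u^{2D}\|^2dt\lesssim\|v_0\|^2$. After enlarging $C$, the two stated bounds follow from \eqref{e:a} and Gronwall's inequality.
\end{proof}

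\subsection{Rapid spin-down}
We close by showing that these solutions admit no $H^1$ bound which is uniform in $\Omega$.

\begin{Corollary}\label{c:spin}
Let $\D$ be a bounded channel or an annulus, and fix $\Gamma$ and $v_0=(u_0,\theta_0)$ with $u_0\neq0$. There are times $t_\Omega\leq\Omega^{-2\sigma}$ such that $\|u(t_\Omega)\|\to0$ as $\Omega\to\infty$. Moreover, for large $\Omega$,
\[
\sup_{0\leq t\leq t_\Omega}\|\nabla u(t)\|\geq\tfrac12\Omega^\sigma\|u_0\| .
\]
\end{Corollary}
\begin{proof}
Since $\D$ is bounded, Theorem \ref{t:1} gives $\int_0^\infty\|u\|^4dt=O(\Omega^{-4\sigma})$, and this yields the times $t_\Omega$. The work done by buoyancy up to time $t_\Omega$ is at most $\Gamma\|v_0\|^2t_\Omega$. The kinetic energy identity then shows that $\int_0^{t_\Omega}\|\nabla u\|^2dt\to\frac12\|u_0\|^2$, which implies the lower bound.
\end{proof}

\appendix
\section{Estimates on $\R^2\times Y$}\label{a:lin}

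\subsection{The free evolution}\label{a:free}
\begin{proof}[Proof of Lemma \ref{l:free}]
Let $\zeta=(\xi,\eta)$ be the frequency dual to $(x,y)$, and let $\lambda(\zeta)=e\cdot\zeta/|\zeta|$. Suppose first that $e$ is not parallel to the $y$-axis. We claim that, for $\varphi\in C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{e:vdc}
\sup_{x,\eta}\Big|\int_{\R^2}\re^{\ri x\cdot\xi+\ri\tau\lambda(\xi,\eta)}\varphi(\xi,\eta)\,d\xi\Big|\leq C_\varphi|\tau|^{-1/3}.
\end{equation}
Given $\zeta\neq0$, choose a unit vector $\vartheta$ in the $\xi$-plane which is not parallel to $\zeta$ and has $\gamma:=e\cdot\vartheta\neq0$. Write the line through $\zeta$ in this direction as $\zeta_0+h\vartheta$, with $\zeta_0\perp\vartheta$ and $\rho=|\zeta_0|>0$. With $\alpha=e\cdot\zeta_0$, we have on this line
\begin{equation}\label{e:line}
\lambda=\frac{\alpha+\gamma h}{(h^2+\rho^2)^{1/2}},\qquad\p_h^2\lambda=\frac{2\alpha h^2-3\gamma\rho^2h-\alpha\rho^2}{(h^2+\rho^2)^{5/2}} .
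\end{equation}
The last numerator has only simple zeros whenever $(\alpha,\gamma)\neq0$. Hence $\p_\vartheta^2\lambda$ or $\p_\vartheta^3\lambda$ is nonzero near $\zeta$. A finite partition of unity and van der Corput's lemma \cite[Ch.~VIII]{Stein} give \eqref{e:vdc}. The constant in that lemma does not depend on the linear part of the phase.

We rescale \eqref{e:vdc} to frequency $k$ and fix $\eta$. The kernel in $x$ of the localized propagator $\re^{\pm\ri\Omega t\lambda}$ is then $O(k^2|\Omega t|^{-1/3})$. Let $I$ be a time interval of length $s/\Omega$. The integral of this bound over $|t|\leq|I|$ is $O(k^2|I|s^{-1/3})$. The $TT^*$ argument for each $\eta$, followed by Plancherel's theorem in $y$, gives
\begin{equation}\label{e:str}
\|\re^{\pm\ri\Omega t\lambda}f\|_{L^2(I;L^\infty_xL^2_y)}\lesssim k\,|I|^{1/2}s^{-1/6}\|f\|
\end{equation}
for every $f$ with frequencies $|\zeta|\sim k$.

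Now decompose $P_kU=U^++U^-+U^0$ orthogonally, according to the eigenvalues $|\zeta|$, $-|\zeta|$ and $0$ of the symbol of $\curl$. The part $U^0$ is a gradient, and Bernstein's inequality gives $\|U^0\|_{\mc X}\lesssim\|P_k\dv U\|_{L^2_tL^2}$. The other parts satisfy
\[
\p_tU^\pm\mp\ri\Omega\lambda U^\pm=F^\pm,\qquad\|F^\pm\|\lesssim k^{-1}\|P_kG_U\| .
\]
Choose $t_0\in I$ with $|I|^{1/2}\|U^\pm(t_0)\|\leq\|U^\pm\|_{L^2(I;L^2)}$. Duhamel's formula from $t_0$, together with \eqref{e:str}, gives
\[
\|U^\pm\|_{L^2(I;L^\infty_xL^2_y)}\lesssim k\,s^{-1/6}\big(\|U^\pm\|_{L^2(I;L^2)}+|I|\,\|F^\pm\|_{L^2(I;L^2)}\big).
\]
We square this and sum over a partition of $\R_+$ into such intervals to obtain the first statement.

If $e$ points along the $y$-axis, then $\lambda=\eta|\zeta|^{-1}$. Formula \eqref{e:line} with $(\alpha,\gamma)=(1,0)$ applies to $|\zeta|^{-1}$, and yields \eqref{e:vdc} with $\tau\eta$ in place of $\tau$ on the right. For a field with zero mean in $y$, the rescaled frequencies satisfy $|\eta|\gtrsim1/k$. The kernel bound becomes $k^2|\Omega t/k|^{-1/3}$, and the rest of the argument is unchanged.
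\end{proof}

\subsection{The anisotropic Ladyzhenskaya inequality}\label{a:lady}
\begin{proof}[Proof of \eqref{e:lady}]
Replacing $f$ by $x\mapsto\|f(x,\cdot)\|_{L^2(Y)}$, we may assume that $f$ is a scalar function on $\R^2$. For $h\in H^1(\R^2)$,
\[
\int|h|^4\leq\Big(\int\sup_{x_1}|h|^2dx_2\Big)\Big(\int\sup_{x_2}|h|^2dx_1\Big)\leq4\|h\|^2\|\p_1h\|\,\|\p_2h\| .
\]
Cover $\R^2$, with bounded overlap, by discs $B_i$ of a fixed small radius. On each disc one of the fields $Z_j$ has length at least $1/4$. It therefore becomes $\p_1$ in flow-box coordinates, with bounds independent of $i$. We apply the last inequality in these coordinates to the pieces of $f$ in a subordinate partition of unity. This gives
\[
\int|f|^4\lesssim\|f\|^2\sum_i\Big(\|f\|_{L^2(B_i)}+\sum_j\|Z_j\cdot\nabla f\|_{L^2(B_i)}\Big)\|f\|_{H^1(B_i)} .
\]
The Cauchy--Schwarz inequality in $i$ completes the proof.
\end{proof}

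\begin{thebibliography}{99}

\bibitem{BMN1} {\sc A.~Babin, A.~Mahalov, and B.~Nicolaenko}, {\em Global regularity of 3D rotating Navier--Stokes equations for resonant domains}, Indiana Univ. Math. J., 48 (1999), pp.~1133--1176.

\bibitem{BMN2} {\sc A.~Babin, A.~Mahalov, and B.~Nicolaenko}, {\em On the regularity of three-dimensional rotating Euler--Boussinesq equations}, Math. Models Methods Appl. Sci., 9 (1999), pp.~1089--1121.

\bibitem{BC} {\sc H.~Bahouri and J.-Y. Chemin}, {\em \'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math., 121 (1999), pp.~1337--1377.

\bibitem{BDG} {\sc D.~Bresch, B.~Desjardins, and D.~G\'erard-Varet}, {\em Rotating fluids in a cylinder}, Discrete Contin. Dyn. Syst., 11 (2004), pp.~47--82.

\bibitem{BGT} {\sc N.~Burq, P.~G\'erard, and N.~Tzvetkov}, {\em Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math., 126 (2004), pp.~569--605.

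\bibitem{Cha} {\sc F.~Charve}, {\em Global well-posedness and asymptotics for a geophysical fluid system}, Comm. Partial Differential Equations, 29 (2005), pp.~1919--1940.

\bibitem{CDGG} {\sc J.-Y. Chemin, B.~Desjardins, I.~Gallagher, and E.~Grenier}, {\em Mathematical Geophysics}, Oxford University Press, 2006.

\bibitem{CS} {\sc B.~Cheng and Z.~N. Sakellaris}, {\em Near resonant approximation of the rotating stratified Boussinesq system on a 3-torus}, arXiv:2202.00757.

\bibitem{CSR} {\sc Y.~Colin de Verdi\`ere and L.~Saint-Raymond}, {\em Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0}, Comm. Pure Appl. Math., 73 (2020), pp.~421--462.

\bibitem{CKRZ} {\sc P.~Constantin, A.~Kiselev, L.~Ryzhik, and A.~Zlato\v s}, {\em Diffusion and mixing in fluid flow}, Ann. of Math., 168 (2008), pp.~643--674.

\bibitem{DWZ} {\sc S.~Dyatlov, J.~Wang, and M.~Zworski}, {\em Mathematics of internal waves in a 2-dimensional aquarium}, Anal. PDE, 18 (2025).

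\bibitem{GRM} {\sc T.~Gallay and V.~Roussier-Michon}, {\em Global existence and long-time asymptotics for rotating fluids in a 3D layer}, J. Math. Anal. Appl., 360 (2009), pp.~14--34.

\bibitem{GW} {\sc R.~Goh and C.~E. Wayne}, {\em Vortices in stably-stratified rapidly rotating Boussinesq convection}, arXiv:1802.05369.

\bibitem{Gre} {\sc H.~P. Greenspan}, {\em The Theory of Rotating Fluids}, Cambridge University Press, 1968.

\bibitem{GM} {\sc E.~Grenier and N.~Masmoudi}, {\em Ekman layers of rotating fluids, the case of well prepared initial data}, Comm. Partial Differential Equations, 22 (1997), pp.~953--975.

\bibitem{Hey} {\sc J.~G. Heywood}, {\em The Navier--Stokes equations: on the existence, regularity and decay of solutions}, Indiana Univ. Math. J., 29 (1980), pp.~639--681.

\bibitem{Ift} {\sc D.~Iftimie}, {\em The resolution of the Navier--Stokes equations in anisotropic spaces}, Rev. Mat. Iberoamericana, 15 (1999), pp.~1--36.

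\bibitem{IMT} {\sc T.~Iwabuchi, A.~Mahalov, and R.~Takada}, {\em Global solutions for the incompressible rotating stably stratified fluids}, Math. Nachr., 290 (2017), pp.~613--631.

\bibitem{IT} {\sc T.~Iwabuchi and R.~Takada}, {\em Global solutions for the Navier--Stokes equations in the rotational framework}, Math. Ann., 357 (2013), pp.~727--741.

\bibitem{Kato} {\sc T.~Kato}, {\em Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary}, in Seminar on Nonlinear Partial Differential Equations, Springer, 1984, pp.~85--98.

\bibitem{Maas} {\sc L.~R.~M. Maas}, {\em Wave focusing and ensuing mean flow due to symmetry breaking in rotating fluids}, J. Fluid Mech., 437 (2001), pp.~13--28.

\bibitem{Mas} {\sc N.~Masmoudi}, {\em Ekman layers of rotating fluids: the case of general initial data}, Comm. Pure Appl. Math., 53 (2000), pp.~432--483.

\bibitem{MR1} {\sc N.~Masmoudi and F.~Rousset}, {\em Stability of oscillating boundary layers in rotating fluids}, Ann. Sci. \'Ec. Norm. Sup\'er., 41 (2008), pp.~955--1002.

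\bibitem{MR2} {\sc N.~Masmoudi and F.~Rousset}, {\em Uniform regularity for the Navier--Stokes equation with Navier boundary condition}, Arch. Ration. Mech. Anal., 203 (2012), pp.~529--575.

\bibitem{OT} {\sc H.~Ohyama and R.~Takada}, {\em Asymptotic limit of fast rotation for the incompressible Navier--Stokes equations in a 3D layer}, J. Evol. Equ., 21 (2021), pp.~2591--2629.

\bibitem{Sohr} {\sc H.~Sohr}, {\em The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.

\bibitem{Stein} {\sc E.~M. Stein}, {\em Harmonic Analysis}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
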